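# A Koch–Tataru theorem for the compressible Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the three-dimensional isentropic compressible Navier–Stokes equations for initial momenta in $bmo^{-1}$ and initial densities that are only bounded above and below. The solution is global for small data. At this regularity the density can lose its upper or lower bound instantly, and we replace these bounds by a BMO estimate along particle paths. Under a Dini condition the density stays bounded and the solution is unique. This covers momenta in the critical spaces $B^{3/p-1}_{p,1}$ for every $p<\infty$, beyond the threshold $p<6$ of the existing theory.

## 1. Introduction

Let $\Omega=\mathbb T^3$ or $\mathbb R^3$. We consider
$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla\rho^\gamma=\mathcal Au,\qquad(\rho,\rho u)|_{t=0}=(\rho_0,m_0),\tag{1.1}
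$$
where $\mathcal A=\mu\Delta+(\mu+\lambda)\nabla\operatorname{div}$, $\mu>0$, $2\mu+3\lambda\ge0$ and $\gamma>1$.

### Previous results

For incompressible fluids, Koch and Tataru [KT] proved global existence for small data in $BMO^{-1}$. This is the scale- and translation-invariant condition for the linear flow to be locally square integrable up to $t=0$. The compressible theory has stopped well short of it.

* **Critical spaces.** Following Danchin [D1], one takes $(\rho_0-1,u_0)\in\dot B^{3/p}_{p,1}\times\dot B^{3/p-1}_{p,1}$, so the density is continuous. Local well-posedness holds for $p<6$ [D2]. Under low-frequency conditions, small solutions are global for $p\le4$ [CD, CMZ1, Ha1], and for $p<6$ by Guo, Song and Yang [GSY]; see also [CG]. Shou and Song [SS] reach $p<2d$ at all frequencies for the Navier–Stokes–Poisson system in $\mathbb R^d$. For $p\ge6$, (1.1) is ill-posed in these spaces [CMZ2, IO].
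* **Bounded densities.** Hoff [H1] constructed global solutions with small energy and subcritical velocity. In three dimensions, uniqueness is known for linear pressure, or under extra regularity assumptions [H2, DFP, DM]. Pescatore and Violini [PV] recently proved uniqueness for general pressure on $\mathbb T^2$, with $H^1$ velocity.
* **$BMO^{-1}$ data.** Haspot [Ha2] treats radial solutions with viscosity proportional to $\rho$. Even for incompressible fluids of variable density, the available results need a subspace of $BMO^{-1}$ [DV], or a density of class at least $C^1$ and a velocity in $L^2$ [HN].

### New results

For a ball $B$, let $\langle f\rangle_B$ be the mean of $f$ and $\|f\|_{q,B}=\langle|f|^q\rangle_B^{1/q}$. Let $\|f\|_{q,r}$ be the supremum of $\|f\|_{q,B}$ over balls of radius $r$, and $\|\cdot\|_q$ the norm of $L^q(\Omega)$. Put
$$
\mathcal C_t(f)=\sup_x\Big(\int_0^t\|f(s)\|_{2,B(x,\sqrt t)}^2ds\Big)^{1/2},\qquad\beta(t)=\mathcal C_t(e^{s\Delta}m_0),\qquad\|m_0\|_{bmo^{-1}}=\sup_{t\le1}\beta(t).
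$$
We always assume, for some $M\ge1$ of any size,
$$
M^{-1}\le\rho_0\le M,\qquad E:=\|\rho_0-1\|_{2}+\|m_0\|_{H^{-1}(\Omega)}<\infty.\tag{1.2}
$$
A *weak solution* on $[0,T]$ has $0\le\rho\in C([0,T];L^1_{loc})$, $u,\rho u\in L^2((0,T)\times\Omega)$ and $\rho^\gamma-1\in L^1(0,T;L^2)$. It satisfies (1.1), with its initial data, against test functions in $C_c^\infty([0,T)\times\Omega)$.

**Theorem 1.** There are $\varepsilon_0,T_0,c,C>0$, depending only on $\mu,\lambda,\gamma,M$, with the following property. Assume (1.2), $T\le T_0$ and $\sup_{t\le T}\beta(t)\le\varepsilon_0$. Let $K(t)=\sup_{s\le t}\beta(s)+t^{1/(2\gamma)}$.

(a) There is a weak solution on $[0,T]$ such that, with $q=c/K(t)$,
$$
\sqrt t\|u(t)\|_\infty+\mathcal C_t(u)\le CK(t),\qquad\|\rho(t)\|_{q,\sqrt t}+\|1/\rho(t)\|_{q,\sqrt t}\le C,\qquad\rho^\gamma\le C/t .
$$

(b) There is $\varepsilon_1>0$, depending also on $T$, such that the solution is global if $E\le\varepsilon_1$. For $t\ge T$ it satisfies $\rho^\gamma\le C/T$ and $\|\rho-1\|_2+\|\sqrt\rho u\|_2\le C_TE$.

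(c) If $\rho_0-1,m_0\in H^\infty$, the solution is smooth.

On the torus $\|m_0\|_{H^{-1}}\lesssim\|m_0\|_{bmo^{-1}}$, so smallness of $\|\rho_0-1\|_2+\|m_0\|_{bmo^{-1}}$ gives global existence. On either domain, (b) allows $m_0=\varepsilon N\sin(2\pi Nx_1)\phi(x)$ with $\phi\in C_c^\infty(\Omega)$ and $\varepsilon$ independent of $N\in\mathbb N$. The Besov theory only reaches amplitudes below $N^{1/2}$.

Write $\dot f=\partial_tf+u\cdot\nabla f$. A weak solution belongs to the Kato-type class $\mathcal K_T$ if the following hold:

* $\rho$ and $1/\rho$ are bounded, and $\rho-1,\ t^{3/2}\dot u\in L^\infty(0,T;L^2)$;
* $u\in L^2(\tau,T;H^1)$ for every $\tau>0$;
* for some bounded function $\kappa$ with $\kappa(0+)=0$ and $\int_0^T\kappa\,dt/t<\infty$,
$$
\sqrt t\|u\|_\infty+t^{3/2}\|\dot u\|_\infty+t^2\|\nabla\dot u\|_{3,\sqrt t}\le\kappa(t).\tag{1.3}
$$

**Theorem 2.** (a) For any $T<\infty$, two solutions in $\mathcal K_T$ with the same data coincide.

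(b) If in Theorem 1 also $\|m_0\|_{\mathcal D}:=\int_0^1\beta(t)\,dt/t<\infty$, then the solution lies in $\mathcal K_T$. In case (b) of Theorem 1 it lies in every $\mathcal K_{T'}$.

(c) For fixed $M$ and $T$, the solution $(\rho,u)\in L^2_{loc}$ depends continuously on such data in $L^2\times(H^{-1}\cap\mathcal D)$.

**Corollary.** Let $1\le p<\infty$. All data satisfying (1.2) with $m_0\in B^{3/p-1}_{p,1}$ have a unique solution in $\mathcal K_T$ for some $T>0$. It is global if $E+\|m_0\|_{B^{3/p-1}_{p,1}}$ is small in terms of $M$ and $p$.

*Proof.* By embedding we may take $p>3$. Hölder's inequality gives $\beta(t)\lesssim t^{-3/(2p)}\sum_j\min(\sqrt t,2^{-j})\|\Delta_jm_0\|_p$. So the Besov norm controls the $bmo^{-1}$ and $\mathcal D$ norms, and $\beta(0+)=0$. ∎

This does not contradict [CMZ2, IO], which measure the velocity rather than the momentum. The next result shows that the weak density bounds in Theorem 1 are unavoidable.

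**Theorem 3.** Let $\rho_0=1$ and $m_0=a\nabla(\chi\log|x|)$, where $\chi\in C_c^\infty(B(0,\frac12))$ equals $1$ near $0$ and $|a|$ is small. Consider the solution constructed in Theorem 1. If $a>0$, then $\operatorname{ess\,inf}\rho(t)=0$ for all small $t>0$. If $a<0$, then $\rho\notin L^\infty((0,t)\times\Omega)$ for every $t>0$.

We do not prove uniqueness for general $bmo^{-1}$ data, and we treat only constant viscosities, without Poisson coupling. On $\mathbb R^3$, our condition on $E$ differs from the low-frequency conditions cited above.

**Method.** We use Hoff's effective flux and material-derivative estimates [H1], and Lions' compactness argument [L]. The main new steps are a Carleson-type energy and entropy estimate that tolerates unbounded densities (§3), and a BMO bound for the flux integrated along trajectories (§4). For uniqueness we compare both the flows and the Lagrangian densities, as [PV] do in two dimensions, and use the effective velocity of [Ha1]. A duality argument handles the infinite initial energy.

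## 2. Tools

Periodic functions are regarded as functions on $\mathbb R^3$. Put
$$
\nu=2\mu+\lambda,\qquad k=\gamma/\nu,\qquad P=\rho^\gamma,\qquad\pi=P-1,\qquad F=\nu\operatorname{div}u-\pi .
$$
Then $\Delta F=\operatorname{div}(\rho\dot u)$.

**Weights.** Let $w=w_{x_0,R}=R^{-3}\exp(-\sqrt{1+|x-x_0|^2/R^2})$ and $|f|_w^2=\int_{\mathbb R^3}|f|^2w$. Then $|\nabla^j\sqrt w|\lesssim R^{-j}\sqrt w$. Integrating $|f|_w^2$ over $x_0\in\Omega$ gives a constant times $\|f\|_2^2$. For $r\le R$, a covering by balls of radius $r$ and Sobolev's inequality give $|f|_w\lesssim\|f\|_{2,r}$ and
$$
|fg|_w\lesssim\|f\|_{3,r}\,(|g|_w+r|\nabla g|_w).\tag{2.1}
$$
Inequality (2.1) also holds with $\|\cdot\|_2$ in place of $|\cdot|_w$.

**Interior elliptic estimates.** Let $\mathcal Af=G+\operatorname{div}H$ in $2B$, where $B$ has radius $r$. For $1<s<\infty$, $2\le q<\infty$ and $\frac1s\le\frac1q+\frac13$,
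$$
\|\nabla f\|_{q,B}\lesssim r\|G\|_{s,2B}+\|H\|_{q,2B}+\min\{r^{-1}\|f\|_{2,2B},\|\nabla f\|_{2,2B}\}.\tag{2.2}
$$
If $H=0$, then
$$
\|\nabla f\|_{L^\infty(B)}+r^{1/4}[\nabla f]_{C^{1/4}(B)}\lesssim r\|G\|_{4,2B}+r^{-1}\|f\|_{2,2B}.\tag{2.3}
$$

**Material derivatives.** For a smooth solution, $\rho f_i=\partial_jS_{ij}$ implies
$$\rho\dot f_i=\partial_j(\dot S_{ij}+S_{ij}\operatorname{div}u-S_{il}\partial_lu_j).$$
Also $\dot P=-\gamma P\operatorname{div}u$. Hence $f=u,\dot u,\ddot u$ solve $\rho\dot f=\mathcal Af+\operatorname{div}H$ with $H=H_0,H_1,H_2$ respectively, where
$$
H_0=-\pi I,\qquad|H_1|\lesssim(|\nabla u|+P)|\nabla u|,\qquad|H_2|\lesssim(|\nabla u|+P)(|\nabla\dot u|+|\nabla u|^2).
$$
Testing such an equation with $fw$ and with $\dot fw$ gives
$$
\tfrac d{dt}|\sqrt\rho f|_w^2+\tfrac32\mu|\nabla f|_w^2\lesssim R^{-2}|f|_w^2+R^{-1}\|u\|_\infty|\sqrt\rho f|_w^2+|H|_w^2,\tag{2.4}
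$$
$$
|\sqrt\rho\dot f|_w^2\lesssim(|\nabla f|_w+|H|_w)(|\nabla\dot f|_w+R^{-1}|\dot f|_w).\tag{2.5}
$$

**Carleson's embedding** [St, Ch. II]. If a measure $\mathfrak m$ satisfies $\mathfrak m((0,r^2)\times B(x,r))\le Ar^3$ for all $x,r$, then $\iint|e^{t\Delta}f|^2d\mathfrak m\lesssim A\|f\|_{L^2(\mathbb R^3)}^2$.

**Smooth solutions.** Data with $\rho_0-1,m_0\in H^\infty$ and $\inf\rho_0>0$ have a unique maximal smooth solution. It continues as long as $1/\rho$ is bounded and $(\rho-1,u)$ is bounded in $(H^1\cap W^{1,6})\times H^2$. This is the classical local theory; see [CCK, HLX].

## 3. The weighted estimate

In §§3–4, $(\rho,u)$ is a smooth solution on $[0,T]$ whose data satisfy the hypotheses of Theorem 1. Let $X(t,y)$ be its flow. Write $\rho=b\sigma$, where
$$
b(t,X(t,y))=\rho_0(y),\qquad\partial_t\sigma+\operatorname{div}(\sigma u)=0,\qquad\sigma(0)=1 .
$$
Thus $M^{-1}\le b\le M$, and $dy=\sigma\,dx$ under $x=X(t,y)$. We make the bootstrap assumptions
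$$
\delta:=\sup_{t\le T}\Big(\sqrt t\|u\|_\infty+\mathcal C_t(u)+t\|\nabla u\|_{4,\sqrt t}+\|\sigma-1\|_{12,\sqrt t}\Big)\le\delta_0,\qquad tP\le M_0:=1+\frac4k.\tag{3.1}
$$
Implicit constants depend only on $\mu,\lambda,\gamma,M$. We choose $\delta_0$ small, and then $\varepsilon_0$ and $T_0$ small.

By (3.1), $|X(t,y)-y|\le2\delta\sqrt t$. Since $|\sqrt\sigma-1|\le|\sigma-1|$, (2.1) gives, for $t\le R^2$,
$$
|f|_w\lesssim|\sqrt\rho f|_w+\delta\sqrt t|\nabla f|_w,\qquad|\sqrt\rho f|_w+|\rho f|_w\lesssim|f|_w+\delta\sqrt t|\nabla f|_w.\tag{3.2}
$$
Since $|\pi|\le\gamma\max(1,\rho)^{\gamma-1}|\rho-1|\lesssim t^{1/\gamma-1}|\rho-1|$, we also have
$$
t\|\pi\|_{12,\sqrt t}\lesssim t^{1/\gamma},\qquad t^{1-1/\gamma}\pi^2\lesssim(\rho-1)\pi.\tag{3.3}
$$

Let $h(\sigma)=\sigma\log\sigma-\sigma+1$. For $\tau\le T$ define
$$
\mathcal N=\tau|\sqrt\rho u(\tau)|_w^2+\tau^3|\sqrt\rho\dot u(\tau)|_w^2+\int_0^\tau\big(|u|_w^2+t|\nabla u|_w^2+t^2|\dot u|_w^2+t^3|\nabla\dot u|_w^2\big)dt,
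$$
$$
\Pi=\int_0^\tau\!\!\int(\rho-1)\pi\,w,\qquad\mathcal H=\sup_{t\le\tau}\int h(\sigma)w .
$$

**Proposition 4.** There is $\vartheta\in(0,\frac12]$ such that, for all $x_0$ and all $R\ge\sqrt\tau/\vartheta$,
$$
\mathcal N+\Pi+\mathcal H\lesssim\int_0^\tau|e^{t\Delta}m_0|_w^2\,dt+\tau|\rho_0-1|_w^2.\tag{3.4}
$$

*Proof.* **Step 1: smoothing.** By (3.2), inequalities (2.4) and (2.5) become, for any $\eta>0$,
$$
\tfrac d{dt}|\sqrt\rho f|_w^2+\mu|\nabla f|_w^2\lesssim t^{-1}|\sqrt\rho f|_w^2+|H|_w^2,\tag{3.5}
$$
$$
t^2|\sqrt\rho\dot u|_w^2\le\eta t^3|\nabla\dot u|_w^2+C_\eta t(|\nabla u|_w^2+|\pi|_w^2).\tag{3.6}
$$
Put $J=\int_0^\tau(|\sqrt\rho u|_w^2+t|\pi|_w^2)\,dt$. Multiplying (3.5) for $f=u$ by $t$ gives $\tau|\sqrt\rho u(\tau)|_w^2+\int_0^\tau t|\nabla u|_w^2\lesssim J$.

On a ball $B$ of radius $\sqrt t$, (2.2) gives $\|\nabla u\|_{4,B}\lesssim A_B+\|\pi\|_{4,2B}$, where $A_B=\sqrt t\|\rho\dot u\|_{2,2B}+\|\nabla u\|_{2,2B}$. Also $\|\nabla u\|_{4,B}\le\delta/t$. According to which of the two terms is larger, we get
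$$\|\nabla u\|_{4,B}^4\lesssim\delta^2t^{-2}A_B^2+\|\pi\|_{4,2B}^4 .$$
Sum over a covering and use $tP+t|\pi|\lesssim1$:
$$
t^3|H_1|_w^2\lesssim\delta^2t^2|\rho\dot u|_w^2+t|\nabla u|_w^2+t|\pi|_w^2 .
$$
Now multiply (3.5) for $f=\dot u$ by $t^3$, and use (3.6) and (3.2). This gives $\mathcal N\lesssim J+\delta^2\mathcal N$. By (3.2) and (3.3),
$$
\mathcal N\lesssim\int_0^\tau|u|_w^2\,dt+\tau^{1/\gamma}\Pi.\tag{3.7}
$$

**Step 2: duality.** In this step $\|\cdot\|$ is the norm of $L^2((0,\tau)\times\mathbb R^3)$. Call $\varphi=\sqrt w\,\psi$ *admissible* if $\psi(\tau)=0$ and $\|\partial_t\psi\|+\|\nabla^2\psi\|\le1$. Then $\nabla\psi$ and $\psi/\sqrt\tau$ are bounded in $L^\infty_tL^2$. So $w^{-1/2}(\partial_t\varphi,\nabla^2\varphi)$ is bounded in $L^2_{t,x}$, and $w^{-1/2}\nabla\varphi$ is bounded in $L^\infty_tL^2$.

We claim that for every bounded $f$ some admissible $\varphi$ satisfies
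$$
\|\sqrt wf\|\lesssim\iint f\cdot(-b\,\partial_t\varphi-\mathcal A\varphi).\tag{3.8}
$$
Solve $-M\partial_t\psi-\mathcal A\psi=\sqrt wf$ with $\psi(\tau)=0$. Since $\iint\partial_t\psi\cdot\mathcal A\psi\ge0$,
$$
M^2\|\partial_t\psi\|^2+\|\mathcal A\psi\|^2\le\|\sqrt wf\|^2 .
$$
Hence $\|(M-b)\partial_t\psi\|\le(1-M^{-2})\|\sqrt wf\|$. Commuting $\mathcal A$ with $\sqrt w$ costs $C\vartheta\|\sqrt wf\|^2$. So the integral in (3.8) is at least $(M^{-2}-C\vartheta)\|\sqrt wf\|^2$. We fix $\vartheta$ small and normalize $\psi$, which proves the claim.

The momentum equation gives
$$
\iint u\cdot(-b\,\partial_t\varphi-\mathcal A\varphi)=\int m_0\cdot\varphi(0)+\mathcal R,\tag{3.9}
$$
$$
\mathcal R=\iint b(\sigma-1)u\cdot\partial_t\varphi+\rho u\otimes u:\nabla\varphi+\pi\operatorname{div}\varphi .
$$
The data term equals $\iint e^{t\Delta}m_0\cdot(-\partial_t\varphi-\Delta\varphi)$, which is $O(\|\sqrt w\,e^{t\Delta}m_0\|)$. We show that
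$$
|\mathcal R|\lesssim\delta\mathcal N^{1/2}+\tau^{1/(2\gamma)}\Pi^{1/2}.\tag{3.10}
$$
For the first term this follows from (2.1). The third is at most $C\int_0^\tau|\pi|_w\,dt$, and (3.3) applies. For the second, $\|\sqrt w\rho u\|\lesssim\mathcal N^{1/2}$, so it suffices to prove
$$\big\||u|(|\nabla\psi|+|\psi|/R)\big\|\lesssim\delta .$$
Write $\psi=e^{t\Delta}\psi(0)+\psi_1$. The first part is handled by Carleson's embedding for the measure $|u|^2\mathbf 1_{t<\tau}\,dx\,dt$. The second has $\psi_1(0)=0$ and $\|\partial_t\psi_1\|+\|\nabla^2\psi_1\|\lesssim1$. Hardy's inequality gives $\|\psi_1/t\|\lesssim1$, and then $\|\nabla\psi_1/\sqrt t\|^2\le\|\psi_1/t\|\,\|\Delta\psi_1\|\lesssim1$. Since $|u|\le\delta/\sqrt t$, (3.10) follows.

Combining (3.7)–(3.10),
$$
\mathcal N\lesssim\int_0^\tau|e^{t\Delta}m_0|_w^2\,dt+\tau^{1/\gamma}\Pi.\tag{3.11}
$$

**Step 3: entropy.** We have
$$
\partial_th(\sigma)+\operatorname{div}(h(\sigma)u)+\nu^{-1}(\sigma-1)\pi=-\nu^{-1}(\sigma-1)F.
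$$
Integrate this against $w$. The transport term contributes $O(\delta\mathcal H)$.

Distinguishing whether or not $|\rho-1|\ge2|b-1|$, we find
$$(\sigma-1)\pi\ge c(\rho-1)\pi-C(b-1)^2 .$$
Moreover $(b-1)^2\lesssim\sigma(b-1)^2+h(\sigma)$, and $\int\sigma(b-1)^2w=\int(\rho_0-1)^2w(X)\,dy\lesssim|\rho_0-1|_w^2$.

For the flux term, write $\sigma-1=-\operatorname{div}\Xi$ with $\Xi=\int_0^t\sigma u\,ds$. Hardy's inequality and (3.2) give $\int_0^\tau t^{-2}|\Xi|_w^2\lesssim\mathcal N$. Testing $\Delta F=\operatorname{div}(\rho\dot u)$ with $Fw$ gives $|\nabla F|_w\lesssim|\rho\dot u|_w+|F|_w/R$. Therefore
$$
\int_0^\tau\Big|\int(\sigma-1)Fw\Big|dt\lesssim\int_0^\tau\frac{|\Xi|_w}t\big(t|\rho\dot u|_w+\sqrt t|F|_w\big)dt\lesssim\mathcal N+\tau^{1/\gamma}\Pi .
$$
Altogether,
$$\mathcal H+\Pi\lesssim(\delta+\tau)\mathcal H+\tau^{1/\gamma}\Pi+\mathcal N+\tau|\rho_0-1|_w^2 .$$
With (3.11), this proves (3.4). ∎

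## 4. The density, and closing the bootstrap

Put $\kappa(t)=\beta(t)+t^{1/(2\gamma)}$. Take $\tau=t$ and $R=\sqrt t/\vartheta$ in (3.4). Uniformly in $x_0$,
$$
\mathcal N+\Pi+\mathcal H\lesssim\kappa(t)^2.\tag{4.1}
$$

**The velocity.** Let $r=\sqrt t$. By Sobolev's inequality and (2.2),
$$
\|u\|_\infty+r\|\nabla u\|_{4,r}\lesssim r^2\|\rho\dot u\|_{12/7,r}+r\|\pi\|_{4,r}+\|u\|_{2,r}.
$$
Here $\|\rho\dot u\|_{12/7,r}\lesssim\|\sqrt\rho\dot u\|_{2,r}$ and $\|u\|_{2,r}\lesssim\|\sqrt\rho u\|_{2,r}+\delta\|u\|_\infty$. So (4.1) and (3.3) give
$$
\sqrt t\|u\|_\infty+\mathcal C_t(u)+t\|\nabla u\|_{4,\sqrt t}\lesssim\kappa(t).\tag{4.2}
$$

**Lemma 5.** Let $t\le T$ and let $B$ have radius $2\sqrt t$. There is $\Lambda(s)\ge0$ with $\int_{t/4}^t\Lambda\lesssim\kappa(t)$ such that, for $s\in[t/4,t]$ and $x,x'\in B$,
$$
|F(s,x)|\le\Lambda,\qquad|F(s,x)-F(s,x')|\le\Lambda\Big(\frac{|x-x'|}{\sqrt t}\Big)^{1/4},
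$$
$$
|u(s,x)-u(s,x')|\le\Lambda|x-x'|+Ct^{1/\gamma-1/2}.
$$

*Proof.* Let $z=\nu^{-1}\nabla\Delta^{-1}(\pi\mathbf 1_{2B})$ on $\mathbb R^3$. By (3.3), $|z|\lesssim\sqrt t\|\pi\|_{4,2B}\lesssim t^{1/\gamma-1/2}$. In $2B$ we have $\mathcal A(u-z)=\rho\dot u$ and $F=\nu\operatorname{div}(u-z)$. Also $\|\rho\dot u\|_{4,2B}\lesssim\|\dot u\|_{6,2B}$. By (2.3) and Sobolev's inequality we may take
$$
\Lambda=C\big(\sqrt t\|\dot u\|_{2,2B}+t\|\nabla\dot u\|_{2,2B}+t^{-1/2}\|u\|_{2,2B}+t^{1/\gamma-1}\big).
$$
Its integral is bounded by (4.1). ∎

Define $Z(t,y)=\int_0^tF(s,X(s,y))\,ds$. Each time interval $[t/4,t]$ contributes $O(\kappa(t))$, and these contributions need not be summable. The next lemma replaces a pointwise bound.

**Lemma 6.** For $t\le T$ we have $\|Z(t)\|_{1,\sqrt t}+\|Z(t)\|_{BMO}\lesssim K(t)$.

*Proof.* The equation for $\sigma$ gives
$$
-Z(t,y)=\nu\log\sigma(t,X(t,y))+\int_0^t\pi(s,X(s,y))\,ds.\tag{4.3}
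$$
We have $\sigma|\log\sigma|\lesssim h+\sqrt h$ and $\sigma|\pi|\lesssim(\rho-1)\pi+\sqrt{(\rho-1)\pi}$. Up to time $t$, the flow maps a ball of radius $\sqrt t$ into its double. Changing variables and using (4.1), we get $\|Z(t)\|_{1,\sqrt t}\lesssim\kappa(t)$. This also bounds the mean oscillation on all larger balls.

Put $t_j=4^{-j}t$. It remains to treat the balls $B=B(y_0,\sqrt{t_n})$. By the first part, $\langle|Z(t_n)|\rangle_B\lesssim K(t)$. For $y\in B$ and $j\le n$, both $X(s,y)$ and $X(s,y_0)$ lie in $B(y_0,2\sqrt{t_j})$ when $s\le t_j$. Set
$$
d_j=t_j^{-1/2}\sup_{t_{j+1}\le s\le t_j}|X(s,y)-X(s,y_0)|.
$$
Then $d_n\le4$. For $j<n$, Lemma 5 and Gronwall's inequality give
$$
d_j\le e^{CK(t)}\big(\tfrac12d_{j+1}+Ct_j^{1/\gamma}\big)\le\tfrac34d_{j+1}+Ct_j^{1/\gamma}.
$$
Taking fourth roots and summing, $\sum_{j<n}d_j^{1/4}\lesssim1$ uniformly in $n$. By the Hölder bound on $F$, the oscillation of $Z(t)-Z(t_n)$ on $B$ is therefore $O(K(t))$. ∎

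Along a trajectory, $(1/P)'=k+k(F-1)/P$. Hence
$$
\frac1{P(t,X(t,y))}=\frac{e^{k(Z(t,y)-t)}}{\rho_0(y)^\gamma}+k\int_0^te^{k(Z(t,y)-Z(s,y))}e^{-k(t-s)}ds.\tag{4.4}
$$
Take $kT_0\le\frac15$. For $\tau\le\min(t,T_0)$, (4.4) gives the implication
$$
k|Z(t,y)-Z(s,y)|\le\tfrac15\ \text{ for all }s\in[t-\tfrac34\tau,t]\quad\Longrightarrow\quad P(t,X(t,y))\le\frac2{k\tau}.\tag{4.5}
$$
By Lemma 5 this applies with $\tau=t$, so $tP\le2/k$.

Formula (4.4) also says that $\sigma^{-\gamma}(t,X)=\int_{[0,t]}e^{k(Z(t)-Z(s))}d\mathfrak m_y(s)$. The positive measure $\mathfrak m_y$ has mass $e^{O(t)}$. It is bounded by $C\bar{\mathfrak m}$, where $\bar{\mathfrak m}$ is Lebesgue measure plus the unit mass at $0$. For $q\ge\gamma$, Jensen's inequality gives
$$
(\sigma^q+\sigma^{-q})(t,X(t,y))\lesssim e^{Cqt}\int_{[0,t]}e^{q(|Z(t,y)|+|Z(s,y)|)/\nu}\,d\bar{\mathfrak m}(s).
$$
Take $q=2c/K(t)$ with $c$ small, and note that $qt\le2c$. By Lemma 6 and the John–Nirenberg inequality, the right side has bounded means on balls of radius $2\sqrt t$. Since $dx=dy/\sigma$, we obtain
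$$
\big\|\exp\big(c|\log\sigma(t)|/K(t)\big)\big\|_{1,\sqrt t}\lesssim1,\qquad\text{and hence}\qquad\|\sigma(t)-1\|_{12,\sqrt t}\lesssim K(t).\tag{4.6}
$$

By (4.2) and (4.6), $\delta\le CK(T)\le\delta_0/2$. We also have $tP\le2/k<M_0$. For a smooth solution the quantities in (3.1) are continuous in $T$ and vanish as $T\to0$. So (3.1) and all its consequences hold on $[0,T]$ as long as the solution exists. These include the bounds of Theorem 1(a).

## 5. Proof of Theorem 1

We take $T_0\le\vartheta^2$. Integrating (3.4) with $R=1$ over $x_0\in\Omega$ gives the same estimate without weights, with right side
$$
\int_0^\tau\|e^{t\Delta}m_0\|_2^2\,dt+\tau\|\rho_0-1\|_2^2\lesssim E^2.\tag{5.1}
$$

### Large times

Here constants may depend on $T$. At time $T$ the density is bounded and $\rho-1=(\sigma-1)+\sigma(b-1)$. So (5.1) gives $\|\rho-1\|_2+\|\sqrt\rho u\|_2+\|\sqrt\rho\dot u\|_2\lesssim E$ at that time.

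Suppose that $P\le M_0/T$ and $Y:=\|\sqrt\rho\dot u\|_2^2\le1$ on $[T,T']$. The usual energy identity gives $\|\rho-1\|_2+\|\sqrt\rho u\|_2\lesssim E$ there. Testing the momentum equation with $u$ gives
$$\|\nabla u\|_2^2\lesssim\sqrt Y\|\sqrt\rho u\|_2+\|\pi\|_2^2\lesssim E .$$
Elliptic regularity gives $\|\nabla u\|_6\lesssim\|\rho\dot u\|_2+\|\pi\|_6\lesssim1$. Hence $\|H_1\|_2^2\lesssim E^{1/2}$.

The unweighted forms of (2.4) and (2.5) now read
$$
Y'+\mu\|\nabla\dot u\|_2^2\lesssim E^{1/2},\qquad Y\le\tfrac\mu2\|\nabla\dot u\|_2^2+CE .
$$
So $Y\lesssim E^{1/2}$. Since $\|\rho-1\|_3$ is small, $\|f\|_{H^1}\lesssim\|\sqrt\rho f\|_2+\|\nabla f\|_2$ for all $f\in H^1$. On any interval $I\subset[T,T']$ of length at most $1$ it follows that
$$
\int_I\|\dot u\|_{H^1}^2\lesssim E^{1/2},\qquad\int_I\|F\|_\infty\lesssim\int_I(\|F\|_2+\|\rho\dot u\|_6)\lesssim E^{1/4}.\tag{5.2}
$$
For small $E$, (5.2) and Lemma 5 on $[T/4,T]$ let us apply (4.5) with $\tau=T$. Thus $P\le2/(kT)$. Both assumptions are strictly improved, so they hold as long as the solution exists.

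### Continuation

On any bounded interval away from $t=0$ covered by these estimates, we have bounds for
$$
\rho\in L^\infty_{t,x},\qquad\rho-1,\ \sqrt\rho\dot u\in L^\infty L^2,\qquad u\in L^\infty(H^1\cap W^{1,6}),\qquad\dot u,\ F\in L^2H^1.\tag{5.3}
$$
We argue as in [HLX]. Let $Q=e+\|\nabla\rho\|_{L^2\cap L^6}$. The equations and the logarithmic inequality for Riesz transforms give
$$
Q'\lesssim\|\nabla u\|_\infty Q+\|\nabla^2u\|_{L^2\cap L^6},\qquad\|\nabla^2u\|_{L^2\cap L^6}\lesssim\|\dot u\|_{H^1}+Q,\qquad\|\nabla u\|_\infty\lesssim\|\dot u\|_{H^1}+\log Q .
$$
So $Q$ is bounded and $\nabla u\in L^1L^\infty$. Hence $1/\rho$ and $\|u\|_{H^2}$ are bounded. The smooth solution therefore exists on $[0,T]$, and globally if $E\le\varepsilon_1$. This proves Theorem 1 for smooth data.

### Compactness

**Lemma 7.** Let $(\rho_n,u_n)$ be smooth solutions whose data satisfy the hypotheses of Theorem 1 with the same $M,T$ and converge to $(\rho_0,m_0)$ in $L^2\times H^{-1}$. Then a subsequence converges in $L^2_{loc}$, up to $t=0$, to a weak solution with these data. Moreover $\rho_n(t)\to\rho(t)$ in $L^2_{loc}$ for each $t$.

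*Proof.* By (5.3), $\partial_tu_n$ is locally bounded in $L^2$ for $t>0$. Along a subsequence, $u_n\to u$ locally uniformly for $t>0$. Also $\rho_n$ and $\rho_n\log\rho_n$ converge weakly in space, locally uniformly in $t>0$. Denote weak limits by bars.

Since $F_n$ is bounded in $L^2H^1$ and $\rho_n\to\rho$ in $C_tH^{-1}_{loc}$, we have $\overline{\rho F}=\rho\bar F$. The limit continuity equation can be renormalized [DL]. So $D=\overline{\rho\log\rho}-\rho\log\rho\ge0$ satisfies
$$
\partial_tD+\operatorname{div}(Du)=-\nu^{-1}(\overline{\rho\pi}-\rho\bar\pi)\le0\qquad(t>0),
$$
because the pressure is increasing. Let $w=w_{0,1}$. Since $\|u\|_\infty$ is integrable at $t=0$, we get $\int D(t)w\le C_t\int D(\tau)w$ for all $0<\tau<t$.

The left side of (5.1) tends to $0$ with $\tau$, uniformly in $n$. Hence so does $\int_\Omega h(\sigma_n(\tau))$. Now
$$
\int(\rho_n\log\rho_n)(\tau)\,w=\int(b_n\sigma_n\log\sigma_n)(\tau)\,w+\int\rho_{0,n}\log\rho_{0,n}\;w(X_n(\tau,y))\,dy .
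$$
As $|X_n-y|\lesssim\sqrt\tau$, it follows that $\int\overline{\rho\log\rho}(\tau)w\to\int\rho_0\log\rho_0\,w$ as $\tau\to0$. The continuity equation gives $\rho(\tau)\rightharpoonup\rho_0$. By convexity, $\int D(\tau)w\to0$, so $D=0$.

Strict convexity now gives strong convergence of $\rho_n(t)$, and strong continuity of $\rho$ at $t=0$. Continuity for $t>0$ follows from renormalization. Finally, by (5.1), (3.2) and (3.3), the norms of $u_n,\rho_nu_n$ in $L^2(0,\tau;L^2)$ and of $\pi_n$ in $L^1(0,\tau;L^2)$ tend to $0$ with $\tau$, uniformly in $n$. So the weak formulation passes to the limit. ∎

Apply Lemma 7 to the data $e^{\Delta/n}(\rho_0,m_0)$. This mollification does not increase $M$, $E$ or $\beta$. The bounds pass to the limit, and Theorem 1 follows. ∎

## 6. Proof of Theorem 2

### Part (b)

It suffices to prove uniform bounds for the smooth approximations on $[0,T']$. Constants may now depend on $T'$ and $\|m_0\|_{\mathcal D}$. Extend the function $\kappa$ of §4 by $1$ for $t>T$.

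We have $\kappa(s)\lesssim\kappa(t)$ for $t/4\le s\le t$. So the Dini condition gives $\kappa(0+)=0$ and $\sum_j\kappa(4^{-j}t)\lesssim1$. By Lemma 5 and (5.2), $Z$ is bounded. By (4.4), so are $\rho$ and $1/\rho$. In view of (4.2), (5.1) and (5.3), only the bounds on $\dot u$ in (1.3) remain.

Fix $t$, write $\kappa=\kappa(t)$, and replace $(\rho,u,P)$ by $(\rho,\sqrt t\,u,tP)(ts,\sqrt t\,x)$. The formulas of §2 are unchanged, with $H_0=-PI$. For $s\in[\frac14,1]$ and $w=w_{x_0,1}$, estimates (4.1), (4.2) and (5.3) give
$$
\|u\|_\infty+\|P\|_\infty+\|\dot u\|_{2,1}\lesssim\kappa,\qquad\int_{1/4}^1|\nabla\dot u|_w^2\,ds\lesssim\kappa^2 .
$$
By (2.2), $\|\nabla u\|_{6,1}+\|H_1\|_{3,1}\lesssim\kappa$. Applying (2.2) again, $\|\nabla\dot u\|_{3,B}\lesssim\|\ddot u\|_{2,2B}+\kappa$ on unit balls. Thus $|H_2|_w\lesssim|\ddot u|_w+\kappa$. With $A=|\nabla\dot u|_w+\kappa$, (2.4) and (2.5) give
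$$
\tfrac d{ds}|\sqrt\rho\ddot u|_w^2+\mu|\nabla\ddot u|_w^2\lesssim|\ddot u|_w^2+\kappa^2,\qquad|\ddot u|_w^2\lesssim A|\nabla\ddot u|_w+A^2 .
$$
Multiply the first inequality by $(s-\frac14)^2$, insert the second, and integrate. This gives $\|\ddot u(1)\|_{2,1}\lesssim\kappa$. At $s=1$, (2.2) and Sobolev's inequality then bound, in turn,
$$\|\nabla\dot u\|_{3,1},\quad\|\dot u\|_{6,1},\quad\|\nabla u\|_{8,1},\quad\|\nabla\dot u\|_{4,1},\quad\|\dot u\|_\infty$$
by $C\kappa$. Scaling back proves (1.3).

### Part (a)

Constants may depend on the two solutions, and $\|\cdot\|=\|\cdot\|_2$. We may assume that both satisfy (1.3) with the same $\kappa\ge t^{1/4}$. Put $g=\kappa/t\in L^1(0,T)$.

**Step 1: structure of one solution.** Let $\mathsf L=(1-\Delta)^{-1}$, $z=-\nu^{-1}\nabla\mathsf L\pi$ and $v=u-z$. Then
$$\rho\dot u=\mathcal Av+\nu z,\qquad F=\nu\operatorname{div}v-\mathsf L\pi .$$
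Since $\pi$ is bounded in $L^2\cap L^\infty$, (1.3) and (2.3) give
$$
\|v\|_{W^{1,\infty}}+\|F\|_\infty+\|\nabla u\|_{3,\sqrt t}\lesssim g,\qquad\|\nabla F\|_3\lesssim t^{-3/2}.\tag{6.1}
$$
For $0<\theta\le1/e$, let $S_\theta$ be a smooth cutoff to frequencies below $1/\theta$, and let $\ell=\log(1/\theta)$. The fields $\nabla z$ and $\nabla F$ are multipliers of order zero applied to $\pi$ and $\rho\dot u$. Summing dyadic blocks, for $f=z$ and for $f=t^{3/2}F$,
$$
\|\nabla S_\theta f\|_\infty\lesssim\ell,\qquad\|f-S_\theta f\|_{L^2\cap L^\infty}\lesssim\theta.\tag{6.2}
$$
Thus $u$ is log-Lipschitz with an integrable constant, and $\operatorname{div}u\in L^1L^\infty$. By [DL], its flow pushes $\rho_0\,dy$ to $\rho\,dx$, and (4.3) holds. In particular, composition with $X(t)$ is bounded on $L^2$.

**Step 2: differences.** Write $\tilde f=f_1-f_2$, and set
$$
\xi=\|X_1-X_2\|,\qquad\zeta=\|\log\rho_1\circ X_1-\log\rho_2\circ X_2\|,\qquad\Theta=\|\tilde v\|+\xi/t+\zeta .
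$$
Both $\xi$ and $\zeta$ are bounded. For $\Phi\in C^1(0,\infty)$,
$$\int\Phi(\rho_i)\phi\,dx=\int\rho_0\,\big(\Phi(\rho_i)/\rho_i\big)(X_i)\,\phi(X_i)\,dy .$$
We use the maximal function inequality $|\phi(x)-\phi(x')|\lesssim|x-x'|(\mathcal M\nabla\phi(x)+\mathcal M\nabla\phi(x'))$. It gives
$$
\Big|\int\tilde\rho\,\phi\Big|\lesssim\xi\|\nabla\phi\|,\qquad\Big|\int(\Phi(\rho_1)-\Phi(\rho_2))\phi\Big|\lesssim\xi\|\nabla\phi\|+\zeta\|\phi\|.\tag{6.3}
$$
Hence $\|\tilde z\|+\|\tilde P\|_{H^{-1}}\lesssim\xi+\zeta$ and $\|\tilde F\|\lesssim\|\nabla\tilde v\|+\xi+\zeta$.

The flow equation, (6.1) and (6.2) give
$$
\xi(t)\lesssim\int_0^t\big(\|\tilde u\|+g\ell\xi+\theta\big)ds.\tag{6.4}
$$
Applying (6.2) at time $s$ with $\theta s/T$ in place of $\theta$, we get
$$\|F_2\circ X_1-F_2\circ X_2\|\lesssim s^{-1/2}\log(eT/s)\,(\ell\xi/s+\theta).$$
So (4.3) gives
$$
\zeta(t)\lesssim\int_0^t\big(\|\nabla\tilde v\|+g(\ell\Theta+\theta)\big)ds.\tag{6.5}
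$$

With $D_1=\partial_t+u_1\cdot\nabla$, the differences satisfy
$$
\rho_1D_1\tilde v-\mathcal A\tilde v=\nu\tilde z-\rho_1D_1\tilde z-\rho_1\tilde u\cdot\nabla u_2-\tilde\rho\,\dot u_2.\tag{6.6}
$$
From $\partial_tP+\operatorname{div}(Pu)=\frac{1-\gamma}\nu P(\pi+F)$ we get
$$
-\nu D_1\tilde z=[u_1^j,\partial_j\nabla\mathsf L]\tilde P+\nabla\mathsf L\Big(-\operatorname{div}(P_2\tilde u)+\tfrac{1-\gamma}\nu\big(\widetilde{P\pi}+P_2\tilde F+F_1\tilde P\big)\Big).
$$
Calderón's commutator estimate [T, §3.6] states that $\|[f,\mathsf T]\phi\|\lesssim\|f\|_{W^{1,\infty}}\|\phi\|_{H^{-1}}$ for $\mathsf T$ with symbol in $S^0_{1,0}$. Use it for $f=v_1+S_\theta z_1$, and use (6.2) for the rest of $u_1$. The other terms are bounded by (6.1) and (6.3). In particular $\|F_1\tilde P\|_{H^{-1}}\lesssim(g+t^{-3/2})\xi+g\zeta\lesssim g\Theta$. Thus
$$\|D_1\tilde z\|\lesssim\|\nabla\tilde v\|+g\ell\Theta+\theta .$$

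For $t>0$ we have $\tilde v\in H^1_{loc}L^2\cap L^2_{loc}H^2$, so we may test (6.6) with $\tilde v$. By (2.1), (1.3), (6.1) and (6.3), the last two terms contribute at most $Cg\Theta(\|\tilde v\|+\sqrt t\|\nabla\tilde v\|)$. Since $tg$ is bounded,
$$
\tfrac d{dt}\|\sqrt{\rho_1}\tilde v\|^2+\mu\|\nabla\tilde v\|^2\lesssim g(\ell\Theta^2+\theta^2).\tag{6.7}
$$

**Step 3: the initial time.** Let $N^2=\int_0^\tau\|\tilde u\|^2dt$. We show that $N=o(\sqrt\tau)$ as $\tau\to0$. Take $\theta=1/e$ in this step.

By (6.4) and Gronwall's inequality, $\xi(t)\lesssim\int_0^t\|\tilde u\|+t$. Hardy's inequality gives $\int_0^\tau\Theta^2\lesssim N^2+\tau$. Multiply (6.7) by $t$ and integrate; the boundary term at $0$ vanishes along a sequence. Since $\|\nabla\tilde z\|\lesssim1$, we obtain $\int_0^\tau t\|\nabla\tilde u\|^2\lesssim N^2+\tau$.

Let $M_1^{-1}\le\rho_1\le M_1$, and solve $-M_1\partial_t\varphi-\mathcal A\varphi=\tilde u$ with $\varphi(\tau)=0$. Squaring and integrating this equation, and its gradient with weight $t$, gives
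$$
\sup_t\|\nabla\varphi\|^2+\int_0^\tau(\|\partial_t\varphi\|^2+\|\nabla^2\varphi\|^2)\lesssim N^2,\qquad\int_0^\tau t\|\nabla\partial_t\varphi\|^2\lesssim N^2+\tau .
$$
Since $u_i\in L^2L^2\cap L^2L^\infty$, this $\varphi$ may be used in the difference of the weak formulations. As in the proof of (3.8),
$$
\frac{N^2}{M_1^2}\le\iint\tilde\rho\,u_2\cdot(\partial_t\varphi+u_2\cdot\nabla\varphi)+\iint\rho_1(\tilde u\otimes u_1+u_2\otimes\tilde u):\nabla\varphi+\iint\tilde P\operatorname{div}\varphi .
$$
The second term is $o(1)N^2$ and the third is $O(\tau N)$. By (6.3), (6.1) and (2.1), the first is at most
$$
C\int_0^\tau\kappa\,\frac\xi t\Big(\|\partial_t\varphi\|+\sqrt t\|\nabla\partial_t\varphi\|+\|\nabla^2\varphi\|+\frac\kappa{\sqrt t}\|\nabla\varphi\|\Big)dt=o(1)(N^2+\tau).
$$
Hence $N=o(\sqrt\tau)$.

It follows that $\xi/t$ is bounded and that $\|\tilde u(t_n)\|\to0$ for some $t_n\to0$. Gronwall's inequality in (6.7), started at $t_n$, shows that $\Theta$ is bounded and $\nabla\tilde v\in L^2L^2$. By (6.5), $\zeta(0+)=0$. Therefore $\|\tilde v(t_n)\|\to0$.

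**Step 4: conclusion.** We can now integrate (6.7) from $0$, for any $\theta$. Let $\bar\Theta(t)=\sup_{s\le t}\Theta(s)$. Together with (6.4) and (6.5), this gives
$$
\bar\Theta(t)\lesssim\theta+\ell\int_0^tg\bar\Theta+\Big(\bar\Theta(t)\,\ell\int_0^tg\bar\Theta\Big)^{1/2}.
$$
By the inequalities of Young and Gronwall, $\bar\Theta(t)\le C\theta^{\,1-C\int_0^tg}$. Letting $\theta\to0$ gives $\Theta=0$ as long as $C\int_0^tg<1$. Finitely many repetitions cover $[0,T]$.

### Part (c)

Let the data $(\rho_0^j,m_0^j)$ converge to $(\rho_0,m_0)$. Any subsequence has a further subsequence with $\sum_j\|m_0^j-m_0\|_{\mathcal D}<\infty$. Along it, the functions $\beta$ have a common Dini majorant.

Approximate the $j$-th solution and its data within $1/j$ by a smooth solution with mollified data. By Lemma 7 and the proof of (b), a subsequence of these smooth solutions converges to a solution in $\mathcal K_T$ with data $(\rho_0,m_0)$. Part (a) identifies the limit. ∎

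## 7. Proof of Theorem 3

Since $|m_0|\lesssim|a|/|x|$, we have $E+\|m_0\|_{bmo^{-1}}\lesssim|a|$. Consider the smooth approximations $(\rho_n,u_n)$ and times $1/n\le t\le|a|^{4\gamma}$. Then $K(t)\lesssim|a|$, so $\delta\lesssim|a|$ on $[0,t]$.

Let $U_n(s)=a\nabla e^{(\nu s+1/n)\Delta}(\chi\log|x|)$. It solves $\partial_sU_n=\mathcal AU_n$ with the same initial momentum. Since $b=1$, $u_n-U_n$ satisfies (3.9) without the data term. So (3.8), (3.10) and (4.1) give
$$\mathcal C_t(u_n-U_n)\lesssim a^2 .$$
Since $\Delta\log|x|=|x|^{-2}$, we also have $a^{-1}\operatorname{div}U_n\ge c/t$ on $[t/4,t]\times B(0,2\sqrt t)$.

Let $|y|\le\sqrt t$ and $|a|\le\theta<1$. Let $\phi\ge0$ be a standard bump of mass one supported in $B(y,\theta\sqrt t)$. By Lemma 5, an integration by parts and (3.3),
$$
Z_n(t,y)-Z_n(t/4,y)=\nu\int_{t/4}^t\!\int\phi\operatorname{div}U_n+O(|a|\theta^{1/4})+O(C_\theta a^2).
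$$
Fix $\theta$ small and then take $|a|$ small. We get $a^{-1}(Z_n(t,y)-Z_n(t/4,y))\ge c'>0$.

Sum this over the times $t,t/4,\dots,4^{1-J}t$, and use the mean bound of Lemma 6 at time $4^{-J}t$. With $B_J=B(0,2^{-J}\sqrt t)$,
$$
a^{-1}\langle Z_n(t)\rangle_{B_J}\ge c'J-C\qquad\text{for }n\ge4^J/t.\tag{7.1}
$$
We compare this with (4.3), where now $\sigma=\rho$ and $dy=\rho_n\,dx$.

Suppose $\rho(t)\ge1/L$. Strong convergence gives $\int_{B(0,1)}\rho_n\log_+\frac1{L\rho_n}\,dx\to0$ at time $t$. Hence $\limsup_n\langle Z_n(t)\rangle_{B_J}\le\nu\log L+t$ for every $J$. If $a>0$, this contradicts (7.1).

Suppose $\rho\le L$ on $[0,t]$. Then $\int_{B(0,1)}\rho_n\log_+(\rho_n/L)\,dx\to0$ at time $t$. Also $\int_0^t\int_{B(0,1)}\rho_n(P_n-L^\gamma)_+\to0$, by (3.3) and dominated convergence. Hence $\liminf_n\langle Z_n(t)\rangle_{B_J}\ge-\nu\log L-tL^\gamma$ for every $J$. If $a<0$, this contradicts (7.1). ∎

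## References

* [CCK] Y. Cho, H. J. Choe, H. Kim, J. Math. Pures Appl. 83 (2004).
* [CD] F. Charve, R. Danchin, Arch. Ration. Mech. Anal. 198 (2010).
* [CG] R. Chen, Z. Guo, *Heat-wave semigroup estimates and the compressible Navier–Stokes equations*, arXiv:2611.22127.
* [CMZ1] Q. Chen, C. Miao, Z. Zhang, Comm. Pure Appl. Math. 63 (2010).
* [CMZ2] Q. Chen, C. Miao, Z. Zhang, Rev. Mat. Iberoam. 31 (2015).
* [D1] R. Danchin, Invent. Math. 141 (2000).
* [D2] R. Danchin, Ann. Inst. Fourier 64 (2014).
* [DFP] R. Danchin, F. Fanelli, M. Paicu, Anal. PDE 13 (2020).
* [DL] R. DiPerna, P.-L. Lions, Invent. Math. 98 (1989).
* [DM] R. Danchin, P. B. Mucha, Comm. Pure Appl. Math. 76 (2023).
* [DV] R. Danchin, I. Vasilyev, arXiv:2305.09027.
* [GSY] Z. Guo, Z. Song, M. Yang, arXiv:2509.17005.
* [H1] D. Hoff, J. Differential Equations 120 (1995), and Arch. Ration. Mech. Anal. 132 (1995).
* [H2] D. Hoff, SIAM J. Math. Anal. 37 (2006).
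* [Ha1] B. Haspot, Arch. Ration. Mech. Anal. 202 (2011).
* [Ha2] B. Haspot, arXiv:1901.03143.
* [HLX] X. Huang, J. Li, Z. Xin, Comm. Pure Appl. Math. 65 (2012).
* [HN] R. Hu, Q.-H. Nguyen, F. Shao, D. Wei, P. Zhang, Z. Zhang, arXiv:2606.20207.
* [IO] T. Iwabuchi, T. Ogawa, J. Math. Soc. Japan 74 (2022).
* [KT] H. Koch, D. Tataru, Adv. Math. 157 (2001).
* [L] P.-L. Lions, *Mathematical Topics in Fluid Mechanics*, Vol. 2, Oxford, 1998.
* [PV] L. Pescatore, A. Violini, arXiv:2610.18178.
* [SS] L.-Y. Shou, Z. Song, *Electrostatic effects on critical regularity and long-time behavior of viscous compressible fluids*, arXiv preprint, February 2026.
* [St] E. M. Stein, *Harmonic Analysis*, Princeton, 1993.
* [T] M. Taylor, *Pseudodifferential Operators and Nonlinear PDE*, Birkhäuser, 1991.
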